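# A Higman embedding theorem for totally disconnected locally compact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compactly generated totally disconnected locally compact (tdlc) group is, up to a compact normal subgroup, an open subgroup of a tdlc group of type $F_\infty$. In contrast with Higman's theorem, no recursion-theoretic hypothesis is needed. We deduce that every countable group is a discrete subgroup of a simple tdlc group of type $F_\infty$, and that such groups form uncountably many quasi-isometry classes. This answers a question of de la Salle and Tessera.

## 1. Introduction

Castellano, Marchionna, Nucinkis and Santos Rego [CMNS] construct locally compact groups with a prescribed open subgroup and controlled compactness properties. For a non-discrete tdlc group $U$, their Theorem A gives a topological right-angled Artin group containing $U$ which is of type $F_n$ if and only if $U$ is. The simple groups of Bonn and Giersbach [BG] likewise inherit the finiteness properties of their input. We study the problem of *improving* finiteness properties by passing to an overgroup.

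**Previous results.** A finitely generated group embeds in a finitely presented group if and only if it is recursively presented [Hig]. The overgroup can be taken of type $F_n$ [BM], and even of type $F_\infty$ [O1]. It can be taken simple and of type $F_\infty$ exactly when the word problem is decidable [O2]. For arbitrary countable groups one obtains only the homological properties $FP_2$ [Lea] and $FP_\infty$ [BM].

For locally compact groups, Caprace and Cornulier [CC] studied embeddings into compactly generated groups. De la Salle and Tessera [ST] constructed a continuum of non-isometric, large-scale simply connected, locally finite vertex-transitive graphs. Their graphs are all quasi-isometric, and they asked whether uncountably many quasi-isometry classes occur. Giersbach [Gie] obtained a continuum of quasi-isometry classes of compactly *generated* non-discrete simple tdlc groups.

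**New results.**

**Theorem A.** *Let $G$ be a compactly generated tdlc group. There are a tdlc group $P$ of type $F_\infty$, an open subgroup $H\le P$ and a compact normal subgroup $K\lhd H$ such that $H/K\cong G$.*

*If $\Gamma\le G$ acts freely on $G/U$ for some compact open subgroup $U$, one can arrange that $H\to G$ splits over $\Gamma$.*

**Theorem B.** *Every countable group is a discrete subgroup of an abstractly simple tdlc group of type $F_\infty$.*

**Corollary C.** *There are uncountably many quasi-isometry classes of simple tdlc groups of type $F_\infty$. In particular, there are uncountably many quasi-isometry classes of large-scale simply connected, locally finite, vertex-transitive graphs.*

To my knowledge these statements are new even with "type $F_\infty$" weakened to "compactly presented" and with "simple" omitted.

The subgroup $K$ cannot be omitted from Theorem A: a group with a discrete open subgroup is discrete, so Higman's obstruction would apply. Nor can compact generation be weakened to $\sigma$-compactness. The modular function of $H/K$ has finitely generated image, whereas that of the restricted product $\prod'_p(\mathbb Q_p\rtimes p^{\mathbb Z})$ does not. I do not know whether every non-discrete $G$ as in Theorem A is itself a closed subgroup of a compactly presented group.

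**Outline.** We construct a contractible cube complex with infinitely many orbits of cubes but only finitely many local pictures in each dimension (§4). Gluing copies of it along a tree merges the orbits with the same picture, and makes their stabilisers compact-by-$FP_\infty$ (§5). We do this from dimension $n$ downwards and let $n\to\infty$ (§6).

The relations of the resulting vertex stabiliser, modulo its compact part, can be enumerated from a set $S\subseteq\mathbb N$ describing $G$. We arrange beforehand that $S$ is stored in a compact extension of a finitely presented group. This makes the final group compactly presented (§7).

## 2. Quoted results

Finiteness properties of tdlc groups are those of [AT, CCC], with integer coefficients.

**(F1)** [CCC] The properties $F_n$ and $FP_n$ are unaffected by quotients by compact normal subgroups and by passage to open subgroups of finite index. A compactly presented group of type $FP_\infty$ is of type $F_\infty$.

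**(F2)** (Brown's criteria [Br2], [CCC, §4].) Let $P$ act on an $(n-1)$-acyclic complex with open cell stabilisers of type $FP_\infty$. Suppose the complex is an increasing union of invariant subcomplexes $X_j$, each with finitely many orbits of cells in each dimension. Then $P$ is of type $FP_n$ if and only if, for all $k<n$ and all $j$, some map $\tilde H_k(X_j)\to\tilde H_k(X_{j'})$ is zero. A tdlc group acting cocompactly on a simply connected complex with compactly presented open stabilisers is compactly presented.

**(F3)** (Belyaev completion; see [RW].) Let $W$ be a commensurated subgroup of an abstract group $Q$. There is a homomorphism from $Q$ to a tdlc group $P$, with dense image, such that the closure $\overline W$ is open and is the profinite completion of $W$. If $A\le Q$ contains a finite-index subgroup of $W$, then $\overline A$ is open and $P/\overline A=Q/A$.

**(F4)** (Relative Higman theorem [Zie], [HS, Ch. 6].) Call $D\ge\Delta$ *finitely presented over* $\Delta$ if it is obtained from $\Delta$ by adding finitely many generators and relations. Let $B$ and $\Delta$ be finitely generated. If the set of relations of $B$ is enumeration reducible to that of $\Delta$, then $B$ embeds in a group finitely presented over $\Delta$.

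**(F5)** [LS, proof of IV.3.1] There is a recursive substitution of words in $a,b$ for countably many letters with the following property. For every set $\mathcal R$ of relators in these letters, the substitution embeds the group they present into $\langle a,b\mid \text{substituted }\mathcal R\rangle$.

**(F6)** [BM, §§3–4] There are a finite set $\mathcal V\ni0$ and a finite set of triples $(i,j,k)$ in $\mathcal V$ with two properties.

* In any abelian group, the equations $x_k=x_i+x_j$ imply $x_0=0$.
* For a group $J$, let $\Sigma(J)$ be generated by copies $\{g_v: g\in J\}$ of $J$, for $v\in\mathcal V$, subject to $[g_i,g'_j]=1$ and $g_k=g_ig_j$ for each triple. Then every copy of $J$ embeds in $\Sigma(J)$.

## 3. A uniform embedding into groups of type $FP_\infty$

We need a version of the $FP_\infty$ embedding theorem that is monotone in the relators. The homological argument is that of [BM] and [O1].

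For a finitely generated group $J$, let $J_r$ be the simplicial set of tuples in $J$ of diameter at most $r$. Call an endomorphism *$n$-null* if for every $r$ there is $s$ such that it induces zero maps $\tilde H_k(J_r)\to\tilde H_k(J_s)$ for all $k\le n$.

**Lemma 3.1.** *Let $\varphi$ be an injective endomorphism of $J$ such that, for each $n$, some power of $\varphi$ is $n$-null. Then $B=\langle J,t\mid tgt^{-1}=\varphi(g)\rangle$ is of type $FP_\infty$.*

*Proof.* By the Bieri–Eckmann criterion [Bie], it suffices to show that $H_n(B;M)=0$ for $n\geq1$ and $M=\prod_I\mathbb ZB$. The chain modules of $J_r$ are finitely generated and free over $\mathbb ZJ$, so
$$H_n(J;M)=\varinjlim_r\ \prod_I\big(\mathbb ZB\otimes_J H_n(J_r)\big).$$
In the Mayer–Vietoris sequence of $B$, the self-map of $H_n(J;M)$ is $1-\tau$, where $\tau(m\otimes c)=mt^{-1}\otimes\varphi(c)$. For $n\ge1$, the hypothesis makes $\tau$ nilpotent, so $1-\tau$ is invertible. On $H_0(J;M)=\prod_I\mathbb Z[B/J]$, the map $1-\tau$ is injective because $\tau$ shifts the $t$-exponent. The lemma follows. ∎

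**Proposition 3.2.** *Let $Y$ be a numbered countable alphabet. There are a recursive family $(u_y)_{y\in Y}$ in the free group $F_3$ and an operator $\Psi$, from sets of words in $Y$ to subsets of $F_3$, such that:*

1. *$B(\mathcal R)=F_3/\langle\!\langle\Psi(\mathcal R)\rangle\!\rangle$ is of type $FP_\infty$, and $y\mapsto u_y$ embeds $\langle Y\mid\mathcal R\rangle$ in it;*
2. *$\Psi$ preserves inclusions and increasing unions, and one algorithm enumerates $\Psi(\mathcal R)$ from any enumeration of $\mathcal R$.*

*Proof.* Apply (F5) to the alphabet $Y\sqcup\{a_v,b_v:v\in\mathcal V\}$. Let $\mathcal M$ be the smallest normal subgroup of $F(a,b)$ containing the substituted forms of

* the words in $\mathcal R$;
* $[c_i,c'_j]$ and $c_k^{-1}c_ic_j$, for $c,c'\in\{a,b\}$ and each triple $(i,j,k)$;
* $r(a_v,b_v)$, for all $r\in\mathcal M$ and $v\in\mathcal V$.

Put $J=F(a,b)/\mathcal M$. Before substitution, these words present $\langle Y\mid\mathcal R\rangle*\Sigma(J)$, so this group embeds in $J$. By (F6) we obtain injective endomorphisms $h_v:g\mapsto g_v$ of $J$, given by words independent of $\mathcal R$.

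Let $\Psi(\mathcal R)$ consist of $\mathcal M$ and the two relators defining the ascending HNN extension along $\varphi=h_0$. Every element of $\mathcal M$ has a finite derivation from $\mathcal R$, which gives (2).

It remains to verify the hypothesis of Lemma 3.1. The identity is $0$-null. Suppose that $\eta=\varphi^m$ is $(n-1)$-null, and let $z\in H_n(J_r)$. Let $\delta,\iota_1,\iota_2:J\to J\times J$ be the diagonal and the factor inclusions, and let $\bar C$ be the augmentation kernel of the chain complex of $J_r$.

The class $\delta_*z-\iota_{1*}z-\iota_{2*}z$ lies in the summand $H_n(\bar C\otimes\bar C)$ of $H_n(J_r\times J_r)$. At a larger scale, $\eta\times\eta$ kills both outer terms of the Künneth sequence for this summand. Hence $\eta^2\times\eta^2$ kills the summand. So $z'=\eta^2_*z$ satisfies $\delta_*z'=\iota_{1*}z'+\iota_{2*}z'$ at a scale depending only on $r$.

Applying the homomorphism $(g,g')\mapsto h_i(g)h_j(g')$ gives $h_{k*}z'=h_{i*}z'+h_{j*}z'$ for each triple, again at a scale depending only on $r$. By (F6), $h_{0*}z'=0$. Thus $\varphi^{2m+1}$ is $n$-null. ∎

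**Corollary 3.3.** *Let $S\subseteq\mathbb N$, and let $\Delta\le\Lambda$ be finitely generated $S$-recursively presented groups. Suppose that $S$ and its complement are enumeration reducible to the set of relations of $\Delta$. Then $\Lambda$ embeds in a group $D$ of type $FP_\infty$ that is finitely presented over $\Delta$.*

*Proof.* We use the factorisation idea of [FZ]. Apply Proposition 3.2 to the free product of all finitely generated $S$-recursive presentations. This gives an $S$-recursively presented group $B$ of type $FP_\infty$ containing all finitely generated $S$-recursively presented groups, in particular $\Lambda$.

By (F4), $B$ embeds in a group finitely presented over a copy of $\Delta$. Add a stable letter conjugating that copy to $\Delta\le\Lambda\le B$. The resulting group $D_1$ is finitely presented over $\Delta$. It is $S$-recursively presented, so it embeds in $B$. The composite $D_1\to B\to D_1$ is $n$-null for every $n$, by (F2) applied to $B$. Let $D$ be its ascending HNN extension, and apply Lemma 3.1. ∎

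## 4. The initial complex

Fix $G$, $U$ and $\Gamma$ as in Theorem A; the case $\Gamma=1$ is allowed. Number the countable set $G/U$. Let $S\subseteq\{1,2,\dots\}$ encode which pairs of finite tuples in $G/U$ lie in the same $G$-orbit.

### 4.1 Storing $S$ in a compactly presented group

Baumslag's group $\Theta=\mathbb F_2[x^{\pm1},(1+x)^{-1}]\rtimes\mathbb Z^2$ is finitely presented [Bau]. It contains $\Theta_0=\mathbb F_2[x^{\pm1}]\rtimes\mathbb Z$, and membership in $\Theta_0$ is decidable.

The shift-invariant bilinear cocycle $c(u,v)=\sum_{j-i\in S}u_iv_j$ on $\mathbb F_2[x^{\pm1}]$ defines a central extension
$$1\to\langle z\rangle\to\Delta\to\Theta_0\to1,\qquad z^2=1,$$
of a kind considered by P. Hall. The group $\Delta$ is finitely generated and has $S$-computable word problem. For $n\geq 1$, lifts of the monomials $1$ and $x^n$ have commutator $z$ if $n\in S$, and commute otherwise. So $S$ and its complement are enumeration reducible to the relations of $\Delta$.

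The next construction adapts the double covers of [ST]. Choose a computable transversal $\mathcal T\ni1$ of $\Theta/\Theta_0$. Put $\Omega=\mathcal T\times\Delta$, and map it two-to-one onto $\Theta$ by $(l,\delta)\mapsto l\bar\delta$. Let $E$ be the group of permutations of $\Omega$ that commute with the right $\Delta$-action and cover a left translation of $\Theta$, with the permutation topology.

A translation can be lifted independently on each sheet $\{l\}\times\Delta$, in exactly two ways. So $E$ is transitive, and there is an exact sequence
$$1\to\langle z\rangle^{\mathcal T}\to E\to\Theta\to1$$
with compact open kernel. In particular, **$E$ is compactly presented**. Let $U_E$ be the stabiliser of $(1,1)$ and $A_E$ the stabiliser of its sheet. Then $U_E\lhd A_E$ and $A_E/U_E=\Delta$.

Put
$$G_*=G\times E,\qquad U_*=U\times U_E,\qquad A_*=U\times A_E.$$

### 4.2 Cubes

Take a Cayley–Abels graph on $G_*/U_*$, of degree $d$, and call its vertices *ordinary*. Add a *special* vertex for each coset $gA_*$, joined to the cosets $gaU_*$ with $a\in A_*$. For $\xi=gU_*$ or $\xi=gA_*$, put $W_\xi=gU_*g^{-1}$. The $W_\xi$-orbit of any neighbour of $\xi$ has at most $d$ elements.

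A *configuration* is a map $x$ from a nonempty finite subset of $\mathbb N$ to the vertices of this graph, with connected image. Order configurations by extension. Let $W_x$ be the intersection of the groups $W_\xi$ over the values $\xi$ of $x$. It is compact and open.

If $x$ has an ordinary value, then each special value is adjacent to an ordinary one, and $W_x=\operatorname{Stab}(x)$. Otherwise $x$ is constant, and $\operatorname{Stab}(x)/W_x\cong\Delta$. In all cases,
$$W_x\cap\operatorname{Stab}(y)=W_y\qquad\text{whenever }x\le y.\tag{1}$$

A *$p$-cube* is an interval $\sigma=[x,y]$ such that the domain of $y$ has $p$ more elements than that of $x$, and every value of $y$ is equal or adjacent to a value of $x$. Such an interval is Boolean, and its subintervals are cubes. The order on $\mathbb N$ orders its coordinates.

We obtain a cubical set $Z$ with a $G_*$-action; all our cubical sets are without degeneracies. The group $\Gamma=\Gamma\times1$ acts freely on its vertices. We write $f\sigma$ for the image of $\sigma$ under an iterated face operator $f$, possibly the identity.

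For a $p$-cube $\sigma=[x,y]$, put $W_\sigma=W_y$. By (1),
$$[W_x:W_\sigma]\le d^{\,p}.\tag{2}$$

**Lemma 4.1.** *$Z$ is contractible.*

*Proof.* Given finitely many configurations, choose a configuration $x^*$ whose domain avoids their domains and whose image contains their images. The inequalities $x\le x\cup x^*\ge x^*$ show that the poset of configurations is contractible.

We now use Stein's argument [Ste]. The chains contained in cubes form a subdivision of $Z$. Add the remaining closed intervals $[x,y]$ in order of increasing length. Each is attached along the suspension of the open interval $(x,y)$, so it suffices to show that $(x,y)$ is contractible.

For $x<w\le y$, let $c(w)$ be the restriction of $w$ to the arguments whose values are equal or adjacent to values of $x$. Connectedness of the image of $w$ gives $c(w)>x$. Also $c(y)<y$, since $[x,y]$ is not a cube. So $w\ge c(w)\le c(y)$ contracts $(x,y)$. ∎

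### 4.3 Cones and types

For $\sigma=[x,y]$, let the *cone* $C_\sigma\subseteq Z$ be the union of the $W_x$-translates of the closed cube $\sigma$. It is finite. It is contractible, being subdivided by a poset with minimum $x$.

Its cells are the $wf\sigma$ with $w\in W_x$. The action preserves domains, so by (1),
$$wf\sigma=f'\sigma\iff f=f'\text{ and }w\in W_{f\sigma}.\tag{3}$$

Let $\Phi_\sigma$ be the image of $W_x$ in $\operatorname{Aut}(C_\sigma)$. The *type* of $\sigma$ is the isomorphism class of the triple $(C_\sigma,\sigma,\Phi_\sigma)$. By (2), **there are finitely many types in each dimension**.

A *cubical groupoid* will mean a sequence of groupoids $\mathcal G_p$ with object sets $Z_p$, with face functors that extend the face maps of $Z$ and satisfy the cubical identities. Morphisms are the identity on objects. We need two examples.

* In $\mathcal I$, the arrows $\sigma\to\sigma'$ are the cosets $gW_\sigma$ with $g\in G_*$ and $g\sigma=\sigma'$.
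* In $\mathcal O$, they are the isomorphisms $(C_\sigma,\sigma,\Phi_\sigma)\to(C_{\sigma'},\sigma',\Phi_{\sigma'})$, modulo precomposition with $W_\sigma$.

Faces in $\mathcal I$ are given by $gW_\sigma\mapsto gW_{f\sigma}$. Faces in $\mathcal O$ are restrictions to $C_{f\sigma}$. These make sense because the stabiliser in $\Phi_\sigma$ of the initial vertex of $f\sigma$ determines both $C_{f\sigma}$ and $\Phi_{f\sigma}$.

There is a natural morphism $\mathcal I\to\mathcal O$. The components of $\mathcal O$ are the types, and its isotropy groups are finite.

**Lemma 4.2.** *$Z$, $\mathcal I$, $\mathcal O$ and the morphism $\mathcal I\to\mathcal O$ are computable from $S$.*

*Proof.* Two tuples in $\Omega$ are in the same $E$-orbit exactly when their images in $\Theta$ are translates of each other and corresponding pairs of entries in a common sheet differ by the same element of $\Delta$. Hence the orbit relation on tuples in $G_*/U_*=G/U\times\Omega$ is $S$-computable.

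Adjacency of ordinary vertices is a finite union of orbits of pairs. We can therefore compute balls in the Cayley–Abels graph, and the permutations induced by a group $W_x$ on its finite orbits. Special vertices are determined by any of their ordinary neighbours. This computes $Z$, the cones and $\mathcal O$.

Let $\sigma=[x,y]$. If $y$ has an ordinary value, there is at most one arrow $\sigma\to\sigma'$ in $\mathcal I$, and the orbit relation decides its existence. Otherwise the arrows are given by $\Delta$-equivariant bijections between the neighbour sets of two special vertices, that is, by elements of $\Delta$. Composition, faces and the map to $\mathcal O$ are computed from the same orbit relation. ∎

## 5. Enlarging stabilisers

In §§5–6, all groups other than $G_*$ are abstract.

A **pattern** is a cubical groupoid $\mathcal G$ with a factorisation $\mathcal I\to\mathcal G\to\mathcal O$ of the natural morphism. Morphisms of patterns respect the factorisations.

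A **host** is a group $R$ with a subgroup $L$, a surjection $\pi:L\to G_*$, and a homomorphism $\rho:\Gamma\to L$ lifting the inclusion of $\Gamma$. The group $L$ acts on $Z$ through $\pi$. Inside a host, $W_\sigma$ denotes the preimage in $L$ of the group defined in §4, so (1)–(3) remain valid. A *map of hosts* is a homomorphism between hosts with the same $(L,\pi,\rho)$ that is the identity on $L$.

A host has a pattern $\mathcal N(R)$. Its arrows $\sigma\to\sigma'$ are the cosets $rW_\sigma$ such that $rW_{f\sigma}r^{-1}=W_{f\sigma'}$ for all $f$. By (3), such an $r$ induces an isomorphism of cones
$$c_r:wf\sigma\mapsto(rwr^{-1})f\sigma',$$
and this defines the morphism to $\mathcal O$.

An **envelope** is a host $Q$ acting on a contractible cubical set $X\supseteq Z$, extending the action of $L$ on $Z$, such that:

* **(E1)** $X=QZ$;
* **(E2)** if $qx=x'$ for vertices $x,x'$ of $Z$, then $qW_xq^{-1}=W_{x'}$;
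* **(E3)** $\rho(\Gamma)$ acts freely on the vertices of $X$.

The *pattern of the envelope* is the subpattern $\mathcal G(Q)\subseteq\mathcal N(Q)$ of cosets $qW_\sigma$ with $q\sigma=\sigma'$. Its components correspond to the $Q$-orbits of cubes, and its isotropy groups are the groups $Q_\sigma/W_\sigma$. For example, $G_*$ acting on $Z$ is an envelope with pattern $\mathcal I$.

Let $\mathcal G$ be a pattern and $T\subseteq Z_p$ a union of types. Let $\beta:\mathcal G|_T\to B$ be a functor to a group, injective on isotropy groups. It gives an embedding $\iota:\mathcal G|_T\to\mathcal O|_T\times B$.

Define the pattern $\mathcal G[\beta]$ by adjoining an arrow $fb:f\sigma\to f\sigma'$ for each arrow $b:\sigma\to\sigma'$ of $\mathcal O|_T\times B$ and each $f$, subject to
$$f(bb')=(fb)(fb'),\qquad f\iota(g)=fg.$$
On $T$ it equals $\mathcal O|_T\times B$. It agrees with $\mathcal G$ on all other cubes of dimension at least $p$.

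**Proposition 5.1.** *Let $Q$ be an envelope with pattern $\mathcal G$, and let $\beta$ be as above.*

**(a)** *There is an envelope with pattern $\mathcal G[\beta]$.*

**(b)** *Let $\phi:Q\to R$ be a map of hosts, and let $\psi:\mathcal G[\beta]\to\mathcal N(R)$ extend the morphism induced by $\phi$. Then there are an envelope $Q'\ge Q$ with pattern $\mathcal G[\beta]$ and a map of hosts $Q'\to R$ that extends $\phi$ and induces $\psi$.*

*Suppose moreover that $(\phi,\psi)$ comes from such a pair $(\phi',\psi')$ for $R'$ by composition with a map of hosts $R'\to R$. Then $Q'\to R$ lifts to a map $Q'\to R'$ that extends $\phi'$ and induces $\psi'$.*

*Proof.* Treating the types one at a time, we may assume that $T$ is a single type.

Let $(\sigma_i)_{i\in I}$, with $1\in I$, represent the $Q$-orbits meeting $T$, with $\sigma_i\in T$. Let $x_i$ be the initial vertex of $\sigma_i$. Put $C=C_{\sigma_1}$ and $\Phi=\Phi_{\sigma_1}$, and let $N$ be the normaliser of $\Phi$ in $\operatorname{Aut}(C)$. Choose isomorphisms of triples $\mu_i:C_{\sigma_i}\to C$ with $\mu_1=\mathrm{id}$. Let $e_i=([\mu_i],1)$ be the corresponding arrow of $\mathcal O|_T\times B$.

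The setwise stabiliser of $C_{\sigma_i}$ in $Q$ is $A_i=Q_{\sigma_i}W_{x_i}$, and $A_i/W_{x_i}=\mathcal G(\sigma_i,\sigma_i)$. The action on the cone, transported by $\mu_i$, together with $\beta$, gives a homomorphism
$$\alpha_i:A_i\to N\times B.$$
Its kernel $V_i$ is the kernel of the action of $W_{x_i}$ on $C_{\sigma_i}$.

By *gluing data* we mean a surjection $\alpha:M\to N\times B$ and embeddings $j_i:A_i\to M$ such that
$$\alpha j_i=\alpha_i,\qquad j_i(V_i)=\ker\alpha.$$
Steps 1–3 turn gluing data into an envelope with pattern $\mathcal G[\beta]$. Steps 4 and 5 construct gluing data.

*Step 1: a tree of spaces.* Let
$$Q'=\langle Q,M,t_i\ (i\in I)\mid t_1=1,\ t_iat_i^{-1}=j_i(a)\ (a\in A_i)\rangle,$$
the fundamental group of a graph of groups with two vertices. The group $M$ acts on $C$ through $N$. Form $X'$ from $(Q'\times_QX)\sqcup(Q'\times_MC)$ by identifying $[qt_i,c]$ with $[q,\mu_ic]$ for $c\in C_{\sigma_i}$.

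This glues contractible complexes along contractible subcomplexes, following the Bass–Serre tree. So $X'$ is contractible, every vertex space embeds, and the vertex spaces containing a given cube form a subtree. Condition (E1) is clear.

Let $\mathfrak q$ be the tree vertex with space $X$ and stabiliser $Q$. The edges at $\mathfrak q$ correspond bijectively to the cones $qC_{\sigma_i}$ with $q\in Q$. An element of $Q$ fixing a vertex of $X'\setminus X$ fixes one of these edges, and so fixes the apex of a cone in $X$. This gives (E3).

Each $p$-cube in $QT$ lies in exactly one of these cones. Hence each $\sigma\in T$ lies in the space of a unique $M$-vertex $\mathfrak m_\sigma$ of the tree, and $Q'_{\sigma_1}=M_{\sigma_1}$. Every $q\in Q'$ taking $\sigma\in T$ to $\sigma'\in T$ therefore has the form
$$q=q_1t_i^{-1}mt_kq_2,\qquad q_1,q_2\in Q,\quad m\in M_{\sigma_1},\quad q_2\sigma=\sigma_k,\quad q_1\sigma_i=\sigma'.$$
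Call such an element a *$T$-move* from $\sigma$ to $\sigma'$.

We have
$$j_i(W_{f\sigma_i})=\alpha^{-1}\big(\operatorname{Stab}_\Phi(f\sigma_1)\times1\big).$$
This group is independent of $i$ and is normalised by $M_{\sigma_1}$. So a $T$-move conjugates $W_{f\sigma}$ to $W_{f\sigma'}$.

Also, $\alpha$ identifies $M_{\sigma_1}/W_{\sigma_1}$ with $\mathcal O(\sigma_1,\sigma_1)\times B$. Sending $t_i$ to $e_i$, we identify the groupoid of $T$-moves, modulo the groups $W_\sigma$, with $\mathcal O|_T\times B$. Since $\alpha j_i=\alpha_i$, this identification can be taken to extend $\iota$.

*Step 2: generators.* Suppose $q\tau=\tau'$, where $q\in Q'$ and $\tau,\tau'$ are cubes of $Z$. We claim that $q$ is a product of elements of $Q$ and $T$-moves, carrying $\tau$ to $\tau'$ through cubes of $Z$, with each $T$-move applied to a face of its source.

If $q\notin Q$, then $\tau'$ lies in every space along the geodesic from $\mathfrak q$ to $q\mathfrak q$. The first edge corresponds to a cone $q_1C_{\sigma_i}$, and we can choose $q_1\in Q$ so that $\tau'=q_1f\sigma_i$.

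The vertex at distance two is $q_1b\,\mathfrak q$, where $b=t_i^{-1}mt_k$ and $m\in M$. Since $M=M_{\sigma_1}j_k(W_{x_k})$, we may take $m\in M_{\sigma_1}$, so that $b$ is a $T$-move. Now $b^{-1}q_1^{-1}q$ takes $\tau$ to $f\sigma_k$ and moves $\mathfrak q$ a shorter distance. The claim follows by induction.

The claim implies (E2), so $Q'$ is an envelope. It also shows that the morphism $\theta:\mathcal G[\beta]\to\mathcal G(Q')$ given by Step 1 is surjective.

*Step 3: relations.* Write an arrow of $\mathcal G[\beta]$ as
$$g_0(f_1b_1)g_1\cdots(f_nb_n)g_n,$$
with $g_l\in\mathcal G$, with $b_l:\tau_l\to\tau_l'$ in $\mathcal O|_T\times B$, and with $n$ minimal. Represent the $g_l$ by elements of $Q$ and the $b_l$ by $T$-moves. We obtain a path in the tree:
$$\mathfrak q,\quad g_0\mathfrak m_{\tau_1'},\quad g_0b_1\mathfrak q,\quad g_0b_1g_1\mathfrak m_{\tau_2'},\quad\dots$$
It does not backtrack at an $M$-vertex, since $b_l\notin Q$ by minimality.

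Backtracking at a $Q$-vertex would mean that $g_lC_{\tau'_{l+1}}=C_{\tau_l}$ for some $l$. Then $g_l\tau'_{l+1}=w\tau_l$ for some $w\in W_x$, where $x$ is the initial vertex of $\tau_l$. It follows that $wf_{l+1}\tau_l=f_l\tau_l$. By (3), $f_l=f_{l+1}=:f$ and $w\in W_{f\tau_l}$. So the arrow $g_l$ is the $f$-face of the arrow $w^{-1}g_l:\tau'_{l+1}\to\tau_l$. The three factors $(fb_l)g_l(fb_{l+1})$ then combine into one, contradicting minimality.

Thus, if $n\ge1$, the product moves $\mathfrak q$ and does not represent an identity arrow. Since $\mathcal G$ embeds in $\mathcal G(Q')$, the morphism $\theta$ is an isomorphism.

*Step 4: proof of (a).* Fix an infinite cardinal $\kappa\ge|Q|,|B|$, and write $F(\cdot)$ for the free group on a set.

Consider a surjection $F'*F(\kappa)\to A$ that kills $F(\kappa)$, where $F'$ is free of rank at most $\kappa$. Multiplying the basis elements of $F(\kappa)$ by suitable elements of $F'$ gives a basis in which every element of $A$ has exactly $\kappa$ preimages. Hence any two such surjections onto $A$ are isomorphic over $A$.

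Put
$$\widehat Q=\Gamma*F(Q)*F(\kappa),\qquad M=F(N\times B)*F(\kappa).$$
Map these onto $Q$ and $N\times B$ in the natural way, using $\rho$ on $\Gamma$ and killing $F(\kappa)$. Then $\widehat Q$ is an envelope, acting on the same $X$ with the same pattern: replace $L$ by its preimage, and $\rho$ by the inclusion of the free factor $\Gamma$.

The preimage $\widehat A_i$ of $A_i$ fixes $x_i$, so by (E3) it meets the conjugates of $\Gamma$ trivially. By Kurosh's theorem, it is free and has $F(\kappa)$ as a free factor. The same is true of the preimage of $\alpha_i(A_i)$ in $M$. The two groups are therefore isomorphic over $\alpha_i(A_i)$. These isomorphisms are gluing data for $\widehat Q$.

*Step 5: proof of (b).* Put
$$M=\{(r,g):\ g\in\mathcal O(\sigma_1,\sigma_1)\times B,\ \ r\in\psi(g)W_{x_1}\}.$$
This is a group, because the elements of the coset $\psi(g)$ normalise $W_{x_1}$. For $r'\in\psi(g)$ and $w\in W_{x_1}$, set
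$$\alpha(r'w,g)=(c_{r'}\circ w,\ \mathrm{pr}_B\,g).$$
This is well defined, since $c_u$ is the action of $u$ when $u\in W_{\sigma_1}$. It is a homomorphism, since $c_{r'}\circ w\circ c_{r'}^{-1}$ is the action of $r'wr'^{-1}$. As $\psi$ is a morphism over $\mathcal O$ and $N=N_{\sigma_1}\Phi$, the map $\alpha$ is surjective with kernel $V_1\times1$.

Choose $r_i\in\psi(e_i)$ with $c_{r_i}=\mu_i$ and $r_1=1$. For $a\in A_i$ with image $\bar a\in\mathcal G(\sigma_i,\sigma_i)$, set
$$j_i(a)=\big(r_i\phi(a)r_i^{-1},\ e_i\iota(\bar a)e_i^{-1}\big).$$
The kernel of $j_i$ lies in $W_{x_i}$, on which $\phi$ is the identity, so $j_i$ is injective. By construction, $\alpha j_i=\alpha_i$ and $j_i(V_i)=V_1\times 1$. The assignments $(r,g)\mapsto r$ and $t_i\mapsto r_i$ extend $\phi$ to $Q'$ and induce $\psi$.

Finally, given $(\phi',\psi')$, the group $M$ constructed from $R'$ maps isomorphically onto the one constructed from $R$, because both are extensions of $\mathcal O(\sigma_1,\sigma_1)\times B$ by $W_{x_1}$. Each $r_i$ has a unique lift in $\psi'(e_i)$. With these lifts, $R'$ gives the same gluing data, and hence the required map $Q'\to R'$. ∎

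## 6. All dimensions at once

An enlargement in dimension $p$ changes the stabilisers in lower dimensions, so we must work downwards. Since $Z$ is infinite-dimensional, this requires a limit.

**Proposition 6.1.** *There is an envelope whose pattern in each dimension $p$ is $\mathcal O_p\times B_p$, where $B_p$ is an $S$-recursively presented group of type $FP_\infty$.*

*Proof. Step 1: patterns.* Let the alphabet $Y_p$ consist of the arrows of $\mathcal I_p$ and the symbols $f(o,u)$, where $k>p$, $o$ is an arrow of $\mathcal O_k$, $u\in F_3$, and $f$ is a face operator from dimension $k$ to dimension $p$. Let $Y_p^n$ consist of the arrows of $\mathcal I_p$ and the symbols with $k\le n$.

Each letter $y$ has a source, a target, faces, and an image $\bar y$ in $\mathcal O$. By Lemma 4.2, we can number the alphabets $S$-computably, uniformly in $p$. Proposition 3.2 then gives words $u_y\in F_3$ **that do not depend on $n$**.

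Fix $n$. For $p=n,n-1,\dots,0$, let $\mathcal R^n_p$ consist of the multiplication table of $\mathcal I_p$ and the following relations, for $p<k\le n$ and all $f$ from dimension $k$ to dimension $p$:
$$
\begin{aligned}
f(o,u)\,f(o',u')&=f(oo',uu')&&(o,o'\text{ composable in }\mathcal O_k),\\
f(1_\sigma,u)&=1&&(\sigma\in Z_k,\ u\in\Psi(\mathcal R_k^n)),\\
f(\bar y,u_y)&=fy&&(y\in Y_k^n).
\end{aligned}
$$

Starting from $\mathcal I$, perform one enlargement in each dimension $p=n,\dots,0$, with $T=Z_p$ and with $\beta:y\mapsto u_y$ taking values in $B(\mathcal R_p^n)$.

To justify this, note that by descending induction the $p$-dimensional groupoid just before step $p$ has generators $Y_p^n$ and relations $\mathcal R_p^n$. The *group* $\langle Y_p\mid\mathcal R_p^n\rangle$ is the free product of a free group and one isotropy group from each component of this groupoid. So $\beta$ is injective on isotropy groups, by Proposition 3.2.

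Call the resulting pattern $\mathcal G^n$. For $p\le n$ we have $\mathcal G^n_p=\mathcal O_p\times B(\mathcal R_p^n)$.

Monotonicity of $\Psi$ gives $\mathcal R_p^n\subseteq\mathcal R_p^{n+1}$, by descending induction on $p$. So the generators and relations of $\mathcal G^n$ are among those of $\mathcal G^{n+1}$, and we have morphisms $\mathcal G^n\to\mathcal G^{n+1}$. Their direct limit $\mathcal G^\infty$ satisfies
$$\mathcal G^\infty_p=\mathcal O_p\times B_p,\qquad B_p=B\Big(\bigcup_{n\geq p}\mathcal R_p^n\Big).$$
The groups $B_p$ are of type $FP_\infty$ and are $S$-recursively presented. It remains to realise $\mathcal G^\infty$ by an envelope.

*Step 2: a common host.* By Proposition 5.1(a), there are envelopes $(Q_n,L_n,\pi_n,\rho_n)$ with patterns $\mathcal G^n$. Fix a nonprincipal ultrafilter $\omega$, and let $R=\prod_\omega Q_n$ be the ultraproduct.

Let $L\le R$ consist of the classes of sequences $g_n\in L_n$ for which $\pi_n(g_n)$ converges in $G_*$ along $\omega$. Let $\pi$ be the limit, and put $\rho=(\rho_n)$. This makes $R$ a host. Since $W_\sigma$ is compact and open in $G_*$, its preimage in $L$ is exactly the ultraproduct of its preimages in the $L_n$.

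An arrow of $\mathcal G^\infty$ comes from a compatible sequence of arrows $q_nW_\sigma$ of $\mathcal G(Q_n)$, defined for all large $n$. By the preceding paragraph, $(q_n)W_\sigma$ is a well-defined arrow of $\mathcal N(R)$. As cones are finite, $c_{(q_n)}=c_{q_n}$ for $\omega$-almost all $n$. We obtain a morphism of patterns $\mathcal G^\infty\to\mathcal N(R)$.

*Step 3: a direct limit of envelopes.* The group $L$ acting on $Z$ is an envelope with pattern $\mathcal I$. For each $n$, apply Proposition 5.1(b) along the enlargements defining $\mathcal G^n$, using $\mathcal G^n\to\mathcal N(R)$. This gives an envelope $(Q^n,X^n)$ with pattern $\mathcal G^n$ and a map of hosts $Q^n\to R$.

The morphism $\mathcal G^n\to\mathcal N(R)$ factors through $\mathcal G^{n+1}=\mathcal G(Q^{n+1})$. Applying the lifting statement of Proposition 5.1(b) at each step, with $R'=Q^{n+1}$, gives a map of hosts $\lambda:Q^n\to Q^{n+1}$ that induces $\mathcal G^n\to\mathcal G^{n+1}$.

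In particular, if $q\sigma=\sigma'$ for cubes of $Z$, then $\lambda(q)\sigma=\sigma'$. So $q\sigma\mapsto\lambda(q)\sigma$ is a well-defined equivariant map $X^n\to X^{n+1}$.

A direct limit of contractible cubical sets is contractible, since each finite subcomplex lifts to a finite stage. Conditions (E1)–(E3) also pass to the limit. Hence $\varinjlim Q^n$, acting on $\varinjlim X^n$, is an envelope with pattern $\mathcal G^\infty$. ∎

## 7. Proof of Theorem A

Let $v$ be a configuration whose only value is the special vertex $A_*$. Then $\mathcal I(v,v)=\Delta$. The pattern $\mathcal I$ embeds in the pattern of any envelope, and $\mathcal O_0$ has exactly one arrow between any two vertices. So Proposition 6.1 gives $\Delta\le B_0$.

By Corollary 3.3, embed $B_0$ in a group $D$ of type $FP_\infty$ that is finitely presented over $\Delta$. Apply Proposition 5.1(a) once more, in dimension $0$, with $\beta:\mathcal O_0\times B_0\to D$. We obtain an envelope $(Q,X)$ such that:

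* there is one orbit of vertices, and there are finitely many orbits of cubes in each dimension;
* each $Q_\sigma/W_\sigma$ is of type $FP_\infty$;
* $Q_v/W_v=D$, and the preimage of $\Delta$ in $Q_v$ is $\pi^{-1}(A_*)$.

**The groups $P$, $H$ and $K$.** By (E2), the groups $W_x$ extend equivariantly to all vertices of $X$. Adjacent vertices have commensurable groups and $X$ is connected, so $Q$ commensurates $W_v$. Let $P$ be the completion given by (F3).

The map $\pi$ extends to a continuous open surjection $\bar\pi:\overline L\to G_*$, where $\overline L$ is open in $P$. Its kernel is compact, since $\bar\pi^{-1}(U_*)=\overline{W_v}$. Put $H=\bar\pi^{-1}(G\times U_E)$. Then $H$ is open and maps onto $G$ with compact kernel $K$, and $\rho$ gives a splitting over $\Gamma$.

**Type $FP_\infty$.** The group $P$ acts on $X$ with the same orbits as $Q$. Its stabilisers are open, and $P_\sigma/\overline{W_\sigma}=Q_\sigma/W_\sigma$ with $\overline{W_\sigma}$ compact. By (F1) and (F2), $P$ is of type $FP_\infty$.

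**Compact presentation.** Put $A=\bar\pi^{-1}(A_*)$. This group is compactly generated, since $A/\overline{W_v}=\Delta$. All word lengths below refer to compact generating sets.

Since $D$ is finitely presented over $\Delta$, the group $P_v$ is obtained from $A$ by adding finitely many generators and a family of relations of bounded length. These relations describe the action of the new generators on $\overline{W_v}$ and lift the finitely many extra relators of $D$.

By Brown's presentation theorem [Br1], $P$ is obtained from $P_v$ by adding a generator $g_e$ for each orbit of edges, a relation for each orbit of squares, and relations describing conjugation by $g_e$ on $P_e$. Each $P_e$ is compactly generated, so these relations can also be taken of bounded length.

Thus $P$ has a presentation on a compact generating set in which all relations, except those of $A$, have bounded length.

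Now $A$ lies in $E'=\bar\pi^{-1}(U\times E)$, which is compactly presented by §4.1 and (F1). Adjoin a compact generating set of $E'$ containing the chosen generators of $A$. Its elements have bounded length in the previous generators of $P$. Every relation of $A$ is a relation of $E'$, and so follows from relations of $E'$ of bounded length.

Hence $P$ is compactly presented, and it is of type $F_\infty$ by (F1). ∎

## 8. Simple overgroups

Let $P$ be a tdlc group of type $F_\infty$ and $O$ a compact open subgroup. Let $\mathsf T$ be Thompson's group acting on the set $\mathbb D$ of dyadic points of the circle. It is simple, contains an involution, is $2$-transitive, and has finitely many orbits on each $\mathbb D^k$. The pointwise stabiliser of a finite set is $\mathsf T$ itself or a finite power of Thompson's group $F$, so it is of type $F_\infty$ [Br2].

Form the tdlc group
$$\mathcal W=\Big({\prod_{\mathbb D}}'\,P\Big)\rtimes\mathsf T,$$
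where the product is restricted with respect to $O$. Wreath products of this kind were studied in [BCK].

The abelian group $A(P,O)=P/O[P,P]$ is finitely generated. Summing coordinates gives a surjection $\mathcal W\to A(P,O)$. Let $\chi$ map $A(P,O)$ onto a cyclic group, possibly trivial, and let $P'$ be the kernel of the composite map on $\mathcal W$.

**Lemma 8.1.** *$P'$ is of type $F_\infty$.*

*Proof.* Fix $n\ge2$. Let $X_r$, for $r\ge1$, be the Rips complexes of a Cayley–Abels graph on $P/O$. Let $\Pi_r\subseteq X_r^{\mathbb D}$ be the complex of product cells in which almost all factors are the base vertex $O$.

The group $\mathcal W$ has finitely many orbits of cells of $\Pi_r$ in each dimension. Up to conjugacy and finite index, each cell stabiliser is the semidirect product of a compact open subgroup and the pointwise stabiliser in $\mathsf T$ of a finite set. So the stabilisers are of type $F_\infty$.

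Since $P$ is of type $F_\infty$, the complex $X_r$ is simply connected for large $r$, and its $n$-skeleton contracts in some $X_s$ with the base vertex fixed. Working coordinatewise, the same two statements hold for $\Pi_r$. By (F1) and (F2), $\mathcal W$ is of type $F_\infty$. This settles the case where $\chi$ has finite image.

Suppose that $\chi$ has image $\mathbb Z$. On vertices, put $h(y)=\sum_i\chi(y_i)$. Let $\Pi_{r,c}$ be the union of the cells of dimension at most $n+1$ whose vertices all satisfy $|h|\le c$. The group $P'$ acts cocompactly on it, with the same stabilisers as above. Take $c$ larger than the variation of $h$ on any cell of $\Pi_r^{(n+1)}$.

Choose an injection $\nu:P/O\to\mathbb Z_{\geq 0}$ with $\nu(O)=0$. Build $\Pi_r^{(n+1)}$ from $\Pi_{r,c}$ by adding vertices in lexicographic order of $(|h(y)|,\sum_i\nu(y_i))$. Each new cell has a unique last vertex, which is determined coordinatewise.

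The descending link of a new vertex is therefore the $n$-skeleton of a join of complexes indexed by $\mathbb D$. Each of these is nonempty, because every vertex of $X_r$ has neighbours with larger and with smaller value of $\chi$. So the descending links are $(n-1)$-connected.

By the Morse lemma [BB], the inclusion $\Pi_{r,c}\to\Pi_r$ induces isomorphisms on homotopy and homology in degrees below $n$. Apply (F2) to a cofinal sequence of the $\Pi_{r,c}$, whose union is the $(n+1)$-skeleton of a contractible complex. It follows that $P'$ is compactly presented and of type $FP_n$. Since $n$ was arbitrary, the lemma follows. ∎

*Proof of Theorem B.* Every countable group embeds in a finitely generated perfect group $\Gamma$ [LS, IV.3]. Apply Theorem A with $G=\Gamma$ and $U=1$. We obtain $\Gamma\le P$, with $P$ of type $F_\infty$, and a compact open subgroup $O$ with $\Gamma\cap O=1$.

We first arrange that $O$ normally generates $P$. Write $A(P,O)$ as a sum of cyclic groups, and let $\chi$ be the projection to one of them. Form $P'$, and put $O'=O^{\mathbb D}\rtimes\langle\epsilon\rangle$, where $\epsilon\in\mathsf T$ is an involution. As $\Gamma$ is perfect, its copy in one coordinate lies in $P'$, and it meets $O'$ trivially.

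The normal closure of $O'$ in $P'$ contains $\mathsf T$. Write $p_i$ for $p\in P$ placed in coordinate $i$, and let $i,j,k$ be distinct. Taking the commutator of $p_ip_k^{-1}$ with an element of $\mathsf T$ that fixes $k$ and sends $i$ to $j$ shows that the normal closure contains $p_jp_i^{-1}$. It therefore contains
$$[p,q]_i=[p_ip_j^{-1},\,q_iq_k^{-1}].$$
These elements, with $O^{\mathbb D}$ and $\mathsf T$, generate the kernel of $\mathcal W\to A(P,O)$. Hence $P'/\langle\!\langle O'\rangle\!\rangle\cong\ker\chi$, which has one cyclic summand fewer. By Lemma 8.1, after finitely many repetitions we may assume that $O$ normally generates $P$.

Let $\bar P$ be the image of $P$ in $\operatorname{Sym}(P/O)$. It is closed, transitive, of type $F_\infty$, and generated by its point stabilisers, which are compact. It contains $\Gamma$, meeting a point stabiliser trivially.

Smith's group $\mathcal U(\bar P,\operatorname{Sym}(3))$ is then an abstractly simple tdlc group [Smi], and it is of type $F_\infty$ [BG, Corollary 1.4]. It acts on a legally labelled tree with local actions $\bar P$ and $\operatorname{Sym}(3)$. Applying an element of $\bar P$ to all labels from $P/O$ gives another legal labelling. This change of labelling is induced by a unique tree automorphism fixing a chosen $\bar P$-vertex, so the local action $\bar P$ lifts to the vertex stabiliser. The lift of $\Gamma$ meets an edge stabiliser trivially and is therefore discrete. ∎

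*Proof of Corollary C.* Tucker-Drob [TD, Theorem 1.1] proved that for any countable family of connected, locally finite, vertex-transitive graphs, some finitely generated group embeds coarsely in none of them. By Theorem B, every finitely generated group embeds coarsely in a Cayley–Abels graph of a simple tdlc group of type $F_\infty$. These graphs therefore form uncountably many quasi-isometry classes. They are large-scale simply connected because the groups are compactly presented. ∎

Only countably many of these classes contain a finitely generated group, since such a group would be finitely presented.
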